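\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Integers}{\mathbb{Z}}
\newcommand{\Prob}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\Expect}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\eps}{\varepsilon}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}

\title{Coupling Hypoelliptic Diffusions on Compact Manifolds:\\
a zero--one law and a non-Brownian filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether an immersion coupling can bring together, even approximately, two copies of a uniformly ergodic hypoelliptic diffusion on a compact manifold. The best achievable probability obeys a zero--one law. It is one whenever the vector fields generate a distal action, and in particular on compact nilmanifolds of every dimension and step. It is zero for an explicit sub-Riemannian Brownian motion on a compact quotient of $\SL(m,\Reals)$: under every immersion coupling, a negative moment of the distance stays bounded for all time. This diffusion is real-analytic, reversible and exponentially mixing. Nevertheless its stationary filtration is not Brownian and cannot be immersed in a Brownian filtration of any dimension, and its semigroup contracts no continuous metric.
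\end{abstract}

\section{Introduction}\label{sec:intro}

Two copies $X$ and $Y$ of a Markov process form an \emph{immersion coupling} if both are adapted to one filtration and each is Markov, with the given semigroup, relative to that filtration. Thus neither copy may anticipate the other. Such couplings are also called co-adapted, and they include all Markovian couplings. A coupling is \emph{successful} if almost surely $X_t=Y_t$ for all large $t$.

Let $M$ be a compact connected manifold with a Riemannian distance $\dist$. We consider the diffusion
\begin{equation}\label{eq:SDE}
\dd X\quad=\quad V_0(X)\,\dd t+\sum_{i=1}^kV_i(X)\circ\dd B^i\,,
\end{equation}
where the vector fields are smooth and $B$ is a standard Brownian motion in $\Reals^k$. Write $P_t$ for its semigroup. The following assumptions are in force throughout.
\begin{itemize}
\item[(A1)] $V_1,\dots,V_k$ are linearly independent at each point.
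\item[(A2)] The \emph{parabolic H\"ormander condition} holds: the smallest Lie algebra that contains $V_1,\dots,V_k$ and is stable under bracketing with $V_0$ spans every tangent space.
\item[(A3)] There is a probability measure $\pi$ with $\sup_x\|P_t(x,\cdot)-\pi\|_{TV}\to0$ as $t\to\infty$.
\end{itemize}
Both (A2) and (A3) hold if $V_1,\dots,V_k$ and their brackets span every tangent space, since H\"ormander's theorem and the support theorem then yield Doeblin's condition. Under (A3) successful couplings always exist if anticipation is allowed. Any obstruction to immersion coupling is therefore due to causality alone.

For elliptic diffusions the basic tools are reflection coupling \cite{LR} and its geometric form \cite{K86,Cr}. The hypoelliptic theory began with Ben Arous, Cranston and Kendall \cite{BCK}, who coupled Brownian motion together with a time integral or a L\'evy area. Kendall and Price \cite{KP} treated iterated time integrals. Kendall \cite{K07} coupled all the L\'evy areas in any dimension, and conjectured that every finite family of iterated integrals could be coupled. B\'en\'efice \cite{Be} studied the subelliptic Brownian motions on $\mathrm{SU}(2)$ and $\SL(2,\Reals)$.

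Banerjee and Kendall \cite{BK} proposed an inductive scheme for planar Brownian motion with its polynomial Stratonovich integrals. They also set out the question behind this programme: does the parabolic H\"ormander condition allow successful immersion coupling from arbitrary starting points? They named nilpotent diffusions as the next class to examine. In the opposite direction, immersion couplings are known to lose in rate, or in $L^p$ control of the distance, in several examples where they do succeed \cite{BK16,BGM,BJ,BCS}.

In this article we weaken the goal as far as seems possible. We ask only that the two copies be \emph{close}, with \emph{some} probability, at \emph{one} time of our choosing. Define
\begin{equation}\label{eq:p}
p\quad=\quad\lim_{\eps\downarrow0}\ \sup\ \Prob{\dist(X_T,Y_T)<\eps}\,,
\end{equation}
where the supremum is over all $T\ge0$ and all immersion couplings on $[0,T]$ with $(X_0,Y_0)$ distributed as $\pi\otimes\pi$. If $p=0$ then immersion couplings can be neither successful nor asymptotically contracting.

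The number $p$ also bears on the theory of filtrations, whose links with coupling go back to Vershik and Tsirelson \cite{V,T,ES01,K15}. Let $(\mathcal F_t)_{t\in\Reals}$ be the completed natural filtration of the stationary diffusion. For a two-sided Brownian motion $W$, of finite or countably infinite dimension, put $\mathcal G_t=\sigma(W_u-W_s:s\le u\le t)$. We call $\mathcal F$ \emph{Brownian} if $\mathcal F=\mathcal G$ for some $W$. We call it \emph{immersible} if some copy of the stationary diffusion is adapted to such a $\mathcal G$ and is Markov, with semigroup $P_t$, relative to $\mathcal G$. The time change $t\mapsto e^t$ turns these into the usual notions on $[0,\infty)$.

For Brownian motion on the circle \cite{ES99}, or on any compact Riemannian manifold \cite{A}, the filtration $\mathcal F$ is Brownian. The classical non-Brownian examples rely on a specially constructed path-dependent drift \cite{DFST}, a branch point \cite{T}, or a sticky point \cite{Wa}.

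Our first result is a dichotomy.

\begin{thm}\label{thm:01}
Either $p=0$ or $p=1$.
\begin{itemize}
\item[(i)] Suppose $p=1$. For each $\eps>0$ there is $T$ such that, from every pair of starting points, some immersion coupling has $\Prob{\dist(X_T,Y_T)<\eps}\ge1-\eps$. The filtration $\mathcal F$ is generated by a $k$-dimensional Brownian motion.
\item[(ii)] Suppose $p=0$. Then $\mathcal F$ is not immersible, and in particular it is not Brownian.
\end{itemize}
\end{thm}

Let $H$ be the group generated by the flows of $V_0,\dots,V_k$. Its action is \emph{distal} if $\inf_{h\in H}\dist(hx,hy)>0$ whenever $x\ne y$.

\begin{thm}\label{thm:distal}
If $H$ acts distally then $p=1$. In particular this is so when $M=\Gamma\backslash G$ is a compact nilmanifold and the vector fields are left-invariant.
\end{thm}

So the nilpotent coupling problem always has a solution in approximate form on compact quotients. This covers Brownian motion in any dimension together with all its iterated Stratonovich integrals up to any order, read modulo a lattice in the free nilpotent group. The theorem makes no claim about exact meeting.

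The main result is that the other alternative occurs. Fix $n\ge64$, let $\mathbb T=(\Integers/4\Integers)^n$ with standard basis $u_1,\dots,u_n$, and put $m=4^n$. Index $m\times m$ matrices by $\mathbb T\times\mathbb T$. An \emph{edge} is an ordered pair $e=(i,i+u_a)$, and $E_e$ is the corresponding matrix unit. Take one independent real Brownian motion $B^e$ for each edge, and set
\begin{equation}\label{eq:example}
B\quad=\quad\sum_eB^eE_e\,,\qquad\qquad \dd X\quad=\quad X\circ\dd B\,.
\end{equation}
This is a left-invariant diffusion on $G=\SL(m,\Reals)$. By a theorem of Borel \cite{Bo}, $G$ has discrete subgroups $\Gamma$ with compact quotient, and the diffusion descends to $M=\Gamma\backslash G$. Any two vertices are joined by a directed path, so the $E_e$ generate the Lie algebra of $G$. Hence (A1)--(A3) hold. The diffusion is reversible with respect to the Haar probability measure $\pi$.

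\begin{thm}\label{thm:main}
For the diffusion \eqref{eq:example} on any compact quotient $\Gamma\backslash G$ there are constants $c,C>0$ with the following property. Under every immersion coupling started from points $x\ne y$, the two copies almost surely never meet, and
\begin{equation}\label{eq:main}
\Expect{\dist(X_t,Y_t)^{-1/3}}\quad\le\quad C\left(1+\frac{e^{-ct}}{\dist(x,y)}\right)\qquad\text{for all }t\ge0\,.
\end{equation}
Consequently $p=0$. The stationary filtration is not Brownian, and cannot be immersed in a Brownian filtration of any dimension.
\end{thm}

To the best of our knowledge, this is the first diffusion with smooth coefficients on a compact manifold that is shown to be mixing and to have a non-Brownian stationary filtration. The theorem answers the general question of \cite{BK} in the negative, even when meeting is replaced by approximate meeting. It also rules out a standard route to exponential ergodicity.

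\begin{cor}\label{cor:W}
For the diffusion of Theorem \ref{thm:main}, there is no continuous metric $\varpi$ on $M$ and no $\kappa>0$ such that the associated $L^1$ Wasserstein distance satisfies
\[
\mathcal W_\varpi\big(P_t(x,\cdot),P_t(y,\cdot)\big)\quad\le\quad e^{-\kappa t}\varpi(x,y)\qquad\text{for all }x,y\in M,\ t>0\,.
\]
\end{cor}

None of the hypoelliptic coupling constructions cited above is used in the proofs, but several earlier ideas are. The passage from couplings to Brownian filtrations rests on a criterion of \'Emery \cite{E}, and the argument for Theorem \ref{thm:01}(ii) is the standard one from the theory of cosiness \cite{T,ES01}. Theorem \ref{thm:distal} uses Furstenberg's structure theorem \cite{F}. It is similar in spirit to Rudolph's work on isometric extensions of Bernoulli shifts \cite{R}.

In Theorem \ref{thm:main} we treat the correlation matrix as a control, following \cite{K07}. Negative powers of the distance serve as Lyapunov functions for the two-point motion of a fixed stochastic flow in \cite{BS}. Here one function has to work for all controls at once. We build it from an implicitly defined gauge, of the kind used on homogeneous groups in \cite{HS}.

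Section \ref{sec:TP} collects preliminaries. Section \ref{sec:deadline} proves Theorems \ref{thm:01} and \ref{thm:distal}. Section \ref{sec:repel} proves Theorem \ref{thm:main} and Corollary \ref{cor:W}.

\section{Technical preliminaries}\label{sec:TP}

By (A1) there are smooth one-forms $\omega^i$ with $\omega^i(V_j)=\delta_{ij}$ for $1\le i,j\le k$. Then $\dd B^i=\omega^i(\circ\,\dd X)-\omega^i(V_0)\,\dd t$, so the driving noise can be read off the path. An immersion coupling is therefore the same as a pair of solutions of \eqref{eq:SDE} whose drivers $B$ and $\tB$ are Brownian motions in a common filtration, with starting points known at time $0$. The coupling is \emph{synchronous} when the increments of $B$ and $\tB$ agree.

A \emph{strategy} of length $T$ is a measurable family of laws for $(B,\tB)$ on $[0,T]$, indexed by the starting pair $(x,y)$, under which both drivers are Brownian in their joint filtration. Conditioning an immersion coupling on $(X_0,Y_0)$ produces a strategy. Indeed the Brownian property amounts to countably many identities, so it holds for almost every starting pair; for the remaining pairs we use synchronous coupling. Strategies can be concatenated, and the choice of the next one may depend measurably on the past.

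Call a non-empty closed set $R\subset M\times M$ \emph{invariant} if it is preserved by the diagonal action of $H$. Write $R^\delta$ for its open $\delta$-neighbourhood. By the support theorem \cite{IW}, a synchronous coupling started in $R$ stays in $R$. Solutions of \eqref{eq:SDE} depend continuously in probability on their starting points, uniformly over $M$. This gives the following holding property.
\begin{itemize}
\item[(Hold)] For each $\tau\ge0$ and $\eps>0$ there is $\delta>0$ such that a synchronous coupling started anywhere in $R^\delta$ lies in $R^\eps$ at time $\tau$ with probability at least $1-\eps$.
\end{itemize}
Extending \eqref{eq:p}, with the same range for the supremum, set
\[
p(R)\quad=\quad\lim_{\delta\downarrow0}\ \sup\ \Prob{(X_T,Y_T)\in R^\delta}\,.
\]
Thus $p=p(\Delta)$, where $\Delta$ is the diagonal.

\begin{lem}\label{lem:cap}
Let $R$ be the intersection of a decreasing family of invariant sets $R_\alpha$. If $p(R_\alpha)=1$ for all $\alpha$, then $p(R)=1$.
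\end{lem}
\begin{proof}
By compactness, each $R^\delta$ contains some $R_\alpha$, and hence contains $R_\alpha^{\delta'}$ for some $\delta'>0$.
\end{proof}

The next lemma is a standard fact about conditionally independent joinings.

\begin{lem}\label{lem:glue}
Let $(X,\hX)$ be an immersion coupling on $[0,T]$ started from $\pi\otimes\pi$. Construct $Y$ so that $X$ and $Y$ are conditionally independent and identically distributed given the whole path of $\hX$. Then $(X,Y)$ is an immersion coupling started from $\pi\otimes\pi$.
\end{lem}
\begin{proof}
Write $\mathcal X_t$, $\mathcal Y_t$, $\widehat{\mathcal X}_t$ for the natural filtrations. The process $\hX$ is Markov relative to $\mathcal Y\vee\widehat{\mathcal X}$. So the conditional law of $(Y_s)_{s\le t}$ given the whole of $\hX$ depends only on $\widehat{\mathcal X}_t$. It follows that $\mathcal Y_t$ is conditionally independent of the pair $(X,\hX)$ given $\widehat{\mathcal X}_t$.

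Hence the future of $X$ has the same conditional law given $\mathcal X_t\vee\widehat{\mathcal X}_t\vee\mathcal Y_t$ as given $\mathcal X_t\vee\widehat{\mathcal X}_t$. So $X$ is Markov in the joint filtration, and by symmetry so is $Y$. At $t=0$, the variable $Y_0$ is independent of $\hX_0$ and conditionally independent of $X_0$ given $\hX_0$. It is therefore independent of $X_0$.
\end{proof}

We shall use two published theorems. The first is stated here in logarithmic time. A filtration is \emph{immersed} in a larger one if its martingales remain martingales there.

\medskip\noindent
\textbf{\'Emery's criterion} \cite[Theorem 1]{E}. \emph{Let $(\mathcal F_t)_{t\in\Reals}$ carry a $k$-dimensional Brownian motion $B$ such that, for all $s\le t$, $\mathcal F_t$ is generated by $\mathcal F_s$ and the increments of $B$ on $[s,t]$. Suppose that for every $U\in L^1(\mathcal F_\infty)$ and $\eps>0$ there are two copies $\mathcal F'$, $\mathcal F''$ of $\mathcal F$ on one probability space such that:
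\begin{itemize}
\item both are immersed in the filtration that they jointly generate;
\item $\mathcal F'_s$ and $\mathcal F''_s$ are independent for some $s\in\Reals$;
\item the copies $U'$, $U''$ of $U$ satisfy $\Expect{|U'-U''|}<\eps$.
\end{itemize}
Then $\mathcal F$ is generated by a $k$-dimensional Brownian motion.}

\medskip\noindent
\textbf{Furstenberg's structure theorem} \cite{F}. \emph{Let a group act minimally and distally by homeomorphisms on a compact metric space $M$. Then there is a decreasing transfinite sequence $(R_\alpha)_{\alpha\le\eta}$ of closed invariant equivalence relations such that:
\begin{itemize}
\item $R_0=M\times M$ and $R_\eta=\Delta$;
\item $R_\lambda=\bigcap_{\alpha<\lambda}R_\alpha$ at each limit ordinal $\lambda$;
\item each extension $M/R_{\alpha+1}\to M/R_\alpha$ is isometric. In particular there is a continuous invariant function $\varrho_\alpha:R_\alpha\to[0,\infty)$ whose zero set is $R_{\alpha+1}$.
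\end{itemize}}

\section{Coupling at a prescribed time}\label{sec:deadline}

\subsection{Repeated trials and the zero--one law}

A pair that is nearly coupled will usually drift apart again, so an approximate success cannot simply be kept. The remedy is to plan the attempts backwards from the final time. An earlier attempt is asked for greater precision, because its result must be held for longer.

\begin{lem}\label{lem:trials}
Let $R$ be invariant, with $p(R)>0$. For each $\eps>0$ there is a strategy, of some length $T$, under which $\Prob{(X_T,Y_T)\in R^\eps}\ge1-2\eps$ from every starting pair. In particular $p(R)=1$.
\end{lem}
\begin{proof}
\textbf{A: A single trial.}
Put $\gamma=p(R)/4$ and fix $\delta>0$. Some strategy takes $\pi\otimes\pi$ into $R^\delta$ with probability at least $2\gamma$. Precede it by a phase of independent motion. By (A3), this phase can be made so long that the law of the pair at its end is within total variation distance $\gamma$ of $\pi\otimes\pi$, wherever it started.

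Call the combined strategy a \emph{trial of precision $\delta$}, and write $L(\delta)$ for its length. From every starting pair it ends in $R^\delta$ with probability at least $\gamma$. The length depends on $\delta$, but $\gamma$ does not.

\medskip\noindent
\textbf{B: Scheduling the trials.}
Choose $r$ with $(1-\gamma)^r\le\eps$ and put $t_0=0$. For $j=1,\dots,r$ in turn, let $\delta_j$ be given by (Hold) with $\tau=t_{j-1}$, and set $t_j=t_{j-1}+L(\delta_j)$. Let $T=t_r$.

Run a trial of precision $\delta_j$ during $[T-t_j,T-t_{j-1}]$, in the order $j=r,r-1,\dots,1$. As soon as a trial $j$ ends in $R^{\delta_j}$, cancel the remaining trials and use synchronous coupling until time $T$.

All trials fail with probability at most $(1-\gamma)^r\le\eps$. If trial $j$ is the first to succeed, then the time remaining is $t_{j-1}$. By the choice of $\delta_j$, the pair then lies in $R^\eps$ at time $T$ with conditional probability at least $1-\eps$.
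\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:01}]
Lemma \ref{lem:trials} with $R=\Delta$ gives the zero--one law and the first assertion of (i).

Suppose $p=1$. The first hypothesis of \'Emery's criterion holds with the driving Brownian motion $B$, by (A1) and pathwise uniqueness for \eqref{eq:SDE}. By density in $L^1$, it suffices to check the second for $U=g(X_{s_1},\dots,X_{s_r})$, where $g$ is continuous and $s_1<\dots<s_r$.

Take the strategy of length $T$ which brings the copies within distance $\delta$ with probability at least $1-\delta$. Run two independent stationary copies up to time $s_1-T$. Apply the strategy on $[s_1-T,s_1]$, and use synchronous coupling afterwards. Both processes are stationary diffusions and are Markov in the joint filtration, so their natural filtrations are immersed in it. By (Hold) and uniform continuity of $g$, we have $\Expect{|U'-U''|}\to0$ as $\delta\to0$. This proves (i).

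For (ii), suppose that $X$ is adapted to, and Markov relative to, the filtration $\mathcal G$ of a two-sided Brownian motion $W$. Given $T>0$, let $W'$ have the same increments as $W$ after time $-T$, and independent increments before that time. Let $Y$ be the same functional of $W'$ as $X$ is of $W$.

Both $W$ and $W'$ are Brownian in their joint filtration. Hence $(X,Y)$ is an immersion coupling on $[-T,0]$, and it starts from $\pi\otimes\pi$. Now $X_0$ is $\mathcal G_0$-measurable. So it is the limit in probability, as $T\to\infty$, of functions of the increments of $W$ on $[-T,0]$. These functions take the same values for $W$ and $W'$. Therefore $\dist(X_0,Y_0)\to0$ in probability, and $p=1$.
\end{proof}

\subsection{Case of a distal action}

\begin{proof}[Proof of Theorem \ref{thm:distal}]
By (A2) and Chow's theorem, $H$ acts transitively. So the structure theorem applies. We show by transfinite induction that $p(R_\alpha)=1$ for all $\alpha\le\eta$. This is trivial for $\alpha=0$, and Lemma \ref{lem:cap} deals with limit ordinals.

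Suppose that $p(R_\alpha)=1$. Fix $\eps>0$ and consider the invariant set
\[
R\quad=\quad\{(x,y)\in R_\alpha:\varrho_\alpha(x,y)\le\eps\}\,.
\]
Since $\varrho_\alpha$ is continuous and vanishes on $\Delta$, there is $r>0$ such that $R$ contains every pair in $R_\alpha$ at distance at most $r$. Partition $M$ into finitely many Borel cells of diameter at most $r$, and let $\nu$ be their number.

Let $\delta>0$. Since $R_\alpha$ is a compact equivalence relation, there is $\delta'>0$ such that
\begin{equation}\label{eq:trans}
(x,z),\,(y,z)\in R_\alpha^{\delta'}\ \text{ and }\ \dist(x,y)\le r
\qquad\Longrightarrow\qquad(x,y)\in R^\delta\,.
\end{equation}
Choose an immersion coupling $(X,\hX)$ from $\pi\otimes\pi$ which ends in $R_\alpha^{\delta'}$ with probability at least $1-1/(4\nu)$. Construct $Y$ as in Lemma \ref{lem:glue}.

Given $\hX$, the points $X_T$ and $Y_T$ are independent and identically distributed. By the Cauchy--Schwarz inequality they fall in the same cell with probability at least $1/\nu$. Hence \eqref{eq:trans} gives
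\[
\Prob{(X_T,Y_T)\in R^\delta}\quad\ge\quad\frac1\nu-\frac{2}{4\nu}\quad=\quad\frac1{2\nu}\,.
\]
As $\nu$ does not depend on $\delta$, we have $p(R)>0$. So $p(R)=1$ by Lemma \ref{lem:trials}. Letting $\eps\downarrow0$ and using Lemma \ref{lem:cap} gives $p(R_{\alpha+1})=1$. This completes the induction.

Finally, a nilpotent Lie group acts distally on its compact quotients \cite{AGH}. In that case one may take the finite tower $R_j=\{(x,xg):g\in G_{j+1}\}$, where $G=G_1\supset G_2\supset\cdots$ is the lower central series.
\end{proof}

\section{A diffusion that resists every immersion coupling}\label{sec:repel}

We now turn to \eqref{eq:example}. Matrices carry the Hilbert--Schmidt inner product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$. For a scalar or matrix-valued martingale differential $\dd N$, we write $\|\dd N\|^2$ for the rate of quadratic variation, summed over all entries. This is the square of a Hilbertian seminorm. Constants $c$ and $C$ may depend on $n$ and $\Gamma$, but never on the coupling.

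\subsection{The invariant difference and its gauge}

Consider any immersion coupling, with drivers $B$ and $\tB$. By the Kunita--Watanabe inequality, $\dd\langle B^e,\tB^f\rangle=J_{ef}\,\dd t$, where the predictable matrix $J$ has operator norm at most $1$. Put
\[
K\quad=\quad I-J\,,\qquad\qquad q\quad=\quad\tr K\,.
\]
Then $K_{ee}\ge0$ for every edge $e$. Also $|J|^2\le\tr I$, so that
\begin{equation}\label{eq:K}
|K|^2\quad=\quad\tr I-2\tr J+|J|^2\quad\le\quad2q\,.
\end{equation}

The map $(x,g)\mapsto(x,xg)$ identifies $M\times\{g\text{ near }I\}$ with a neighbourhood of the diagonal. While the pair is in this neighbourhood, write $Y=XZ$ and $Z=I+A$. Locally in time, $Z=X^{-1}Y$ for suitable lifts to $G$. Since $E_e^2=0$, the lifts satisfy the It\^o equations $\dd Y=Y\,\dd\tB$ and $\dd(X^{-1})=-\dd B\,X^{-1}$. Therefore
\begin{equation}\label{eq:Z}
\dd A\quad=\quad\mathcal N(Z)+\Big(\mathcal K(Z)-\sum_eE_eZE_e\Big)\dd t\,,
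\end{equation}
where, for any matrix $F$,
\[
\mathcal N(F)\quad=\quad F\,\dd\tB-\dd B\,F\,,\qquad\qquad
\mathcal K(F)\quad=\quad\sum_{e,f}K_{ef}\,E_eFE_f\,.
\]

We sort matrix entries into four levels. Represent $v\in\mathbb T$ by digits $v_a\in\{0,1,2,3\}$, and define its \emph{level} to be $\min\{3,\sum_av_a\}$. The level of the entry $(i,j)$ is that of $j-i$. Thus level $0$ is the diagonal and level $1$ consists of the edges. Three facts about levels will be used.
\begin{itemize}
\item[(L1)] If $v$ has level $l\le2$, then $v+u_a$ has level $l+1$ for every $a$.
\item[(L2)] If $v$ has level $3$, then $v+u_a$ has level $3$ for all but at most one $a$.
\item[(L3)] The reverse of an edge has level $3$. Any two vertices are joined by at most two directed paths of length two.
\end{itemize}
For (L2), note that the level can drop only if $v_a=3$ and the other digits sum to at most $2$. This determines $a$. The other two facts are immediate.

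Let $\Pi_l$ be the projection onto the entries of level $l$, and write $F_l=\Pi_lF$. Assign the weights
\[
w_0=w_1=1\,,\qquad w_2=2\,,\qquad w_3=3\,.
\]
For $A\ne0$ define the \emph{gauge} $\rho=\rho(A)>0$ by the equation
\begin{equation}\label{eq:gauge}
\sum_{l=0}^3b_l\quad=\quad1\,,\qquad\qquad\text{where }\ b_l=\rho^{-2w_l}|A_l|^2\,.
\end{equation}
It is smooth by the implicit function theorem. When $\rho\le1$ we have
\begin{equation}\label{eq:compare}
\rho^3\quad\le\quad|A|\quad\le\quad\rho\,.
\end{equation}

Let $\Lambda=\sum_l\rho^{-w_l}\Pi_l$, and introduce
\[
\xi=\Lambda A\,,\qquad
\mu_1=\sum_lw_lb_l\,,\qquad
\mu_2=\sum_lw_l^2b_l\,,\qquad
\theta=\mu_2^{-1/2}\sum_lw_l\,\xi_l\,.
\]
Then $1\le\mu_1\le3$ and $\mu_2\ge1$. Both $\xi$ and $\theta$ have norm $1$, and the level $1$ part of each has norm at most $\sqrt{b_1}$. Split the rescaled increment into its martingale and drift parts:
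\[
\Lambda\,\dd A\quad=\quad\dd N+\beta\,\dd t\,.
\]

\begin{lem}\label{lem:ito}
While $A\ne0$, the drift of $1/\rho$ is at most $-\mathcal E/(2\mu_1\rho)$, where
\[
\mathcal E\quad=\quad\|\dd N\|^2+2\langle\xi,\beta\rangle-2\|\langle\theta,\dd N\rangle\|^2-\|\langle\xi,\dd N\rangle\|^2\,.
\]
\end{lem}
\begin{proof}
Put $h=\log\rho$. It\^o's formula, applied to $\sum_le^{-2w_lh}|A_l|^2=1$, gives
\[
2\mu_1\,\dd h\quad=\quad2\langle\xi,\dd N\rangle+\big(2\langle\xi,\beta\rangle+\|\dd N\|^2\big)\dd t
+2\mu_2(\dd h)^2-4\sqrt{\mu_2}\,\langle\theta,\dd N\rangle\,\dd h\,.
\]
On completing the square, the last two terms sum to at least $-2\|\langle\theta,\dd N\rangle\|^2\dd t$. The martingale part of $\dd h$ is $\langle\xi,\dd N\rangle/\mu_1$. Since $\mu_1\ge1$, it follows that
\[
\tfrac12(\dd h)^2\quad\le\quad\frac{\|\langle\xi,\dd N\rangle\|^2}{2\mu_1}\,\dd t\,.
\]
Now use $\dd e^{-h}=e^{-h}\big(-\dd h+\frac12(\dd h)^2\big)$.
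\end{proof}

\subsection{A drift estimate valid for all controls}

The mechanism is as follows. A discrepancy at one level injects noise into the next level in about $n$ orthogonal directions, and the radial part of this noise is only a small fraction of the total. Level $3$ injects noise into itself. A coupling can also create drift, through $\mathcal K$, but by \eqref{eq:K} it must then add noise at level $1$. For large $n$ the noise always prevails.

\begin{lem}\label{lem:key}
There are $\rho_0,c>0$ such that $\mathcal E\ge c$ whenever $0<\rho\le\rho_0$, for every value of $J$.
\end{lem}
\begin{proof}
Assume that $\rho\le1/(20\sqrt n)$. The diagonal entries of $Z$ then lie in $[0.9,1.1]$. Define
\[
S=\rho^{-2}(b_1+b_2)+b_3\,,\qquad
Q=\rho^{-2}q\,,\qquad
D=\sum_{(i,j)\text{ an edge}}(A_{ii}-A_{jj})^2\,.
\]
From \eqref{eq:K} and \eqref{eq:gauge},
\begin{equation}\label{eq:S}
S=\rho^{-4}|A_1|^2+\rho^{-6}|A_2+A_3|^2\,,\qquad
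b_1+b_2+b_3\le S\le\rho^{-2}\,,\qquad
\rho^{-1}|K|\le\sqrt{2Q}\,.
\end{equation}

Multiplication by $E_e$, on either side, changes the index difference $j-i$ of an entry by a basis vector. So by (L1) we have $\dd N=\dd N^*+\dd N'$, where
\begin{align*}
\dd N^*\quad&=\quad\rho^{-1}\mathcal N(I+A_0)\;+\;\rho^{-2}\mathcal N(A_1)\;+\;\rho^{-3}\,\Pi_3\,\mathcal N(A_2+A_3)\,,\\
\dd N'\quad&=\quad\Lambda(\Pi_0+\Pi_1+\Pi_2)\,\mathcal N(A_3)\,.
\end{align*}
The three terms of $\dd N^*$ lie in levels $1$, $2$ and $3$ respectively. For any $F$ we have $\|F\,\dd\tB\|^2=\|\dd B\,F\|^2=n|F|^2$. Hence the remainder satisfies
\begin{equation}\label{eq:rem}
\|\dd N'\|^2\quad\le\quad4n\rho^{-4}|A_3|^2\quad=\quad4n\rho^2b_3\quad\le\quad0.01\,S\,.
\end{equation}

\medskip\noindent
\textbf{Step 1: The total noise.}
At the edge $e=(i,j)$, the entry of $\mathcal N(I+A_0)$ is $Z_{ii}\,\dd\tB^e-Z_{jj}\,\dd B^e$. Its rate of quadratic variation is $(A_{ii}-A_{jj})^2+2Z_{ii}Z_{jj}K_{ee}$. Summing over edges,
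\begin{equation}\label{eq:lev1}
\|\mathcal N(I+A_0)\|^2\quad\ge\quad D+\tfrac32q\,.
\end{equation}

Next let $(F,\Pi)$ be either $(A_1,\Pi_2)$ or $(A_2+A_3,\Pi_3)$. Then
\[
\|\Pi\,\mathcal N(F)\|^2\quad=\quad\sum_f|\Pi(FE_f)|^2+\sum_e|\Pi(E_eF)|^2-2\sum_{e,f}J_{ef}L_{ef}\,,
\]
where $L_{ef}=\langle\Pi(E_eF),\Pi(FE_f)\rangle$. By (L1) and (L2), each of the first two sums is at least $(n-1)|F|^2$.

Write $e=(i,j)$ and $f=(i',j')$. The matrix $E_eF$ is supported on row $i$, and $FE_f$ on column $j'$. So $L_{ef}$ equals either $F_{jj'}F_{ii'}$ or $0$, and it follows that $|L|\le|F|^2$. Moreover $L_{ee}=0$, because $F$ has zero diagonal. We may therefore replace $-J$ by $K$ in the last sum, and obtain
\begin{equation}\label{eq:lev23}
\|\Pi\,\mathcal N(F)\|^2\quad\ge\quad\big(2(n-1)-2|K|\big)|F|^2\,.
\end{equation}
By \eqref{eq:S}, $|K|S\le\rho^{-1}|K|\sqrt S\le\sqrt{2QS}$. Thus \eqref{eq:lev1} and \eqref{eq:lev23} give
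\[
\|\dd N^*\|^2\quad\ge\quad\rho^{-2}D+\tfrac32Q+2(n-1)S-2\sqrt{2QS}\,.
\]
Since $\|\dd N\|^2\ge\frac23\|\dd N^*\|^2-2\|\dd N'\|^2$, we conclude from \eqref{eq:rem} that
\begin{equation}\label{eq:total}
\|\dd N\|^2\quad\ge\quad\tfrac23\rho^{-2}D+Q+\tfrac43(n-1)S-\tfrac43\sqrt{2QS}-0.02\,S\,.
\end{equation}

\medskip\noindent
\textbf{Step 2: The radial noise.}
For any matrices $\zeta$ and $F$,
\[
\langle\zeta,\mathcal N(F)\rangle\quad=\quad\langle F^\top\zeta,\dd\tB\rangle-\langle\zeta F^\top,\dd B\rangle\,.
\]
Hence $\|\langle\zeta,\mathcal N(F)\rangle\|\le2|F|_{\mathrm{op}}|\zeta|$, with no factor of $n$. Let $\zeta$ be $\xi$ or $\theta$, so that $|\zeta|=1$ and $|\zeta_1|\le\sqrt{b_1}$. Using \eqref{eq:S}, \eqref{eq:rem} and the Cauchy--Schwarz inequality,
\begin{align*}
\|\langle\zeta,\dd N\rangle\|\quad
&\le\quad2.2\,\rho^{-1}|\zeta_1|+2\big(\rho^{-2}|A_1||\zeta_2|+\rho^{-3}|A_2+A_3||\zeta_3|\big)+0.1\sqrt S\\
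&\le\quad4.3\sqrt S\,.
\end{align*}
Therefore
\begin{equation}\label{eq:radial}
2\|\langle\theta,\dd N\rangle\|^2+\|\langle\xi,\dd N\rangle\|^2\quad\le\quad56\,S\,.
\end{equation}

\medskip\noindent
\textbf{Step 3: The drift.}
With $e=(i,j)$ and $f=(i',j')$, the matrix $E_eFE_f$ has the single entry $F_{ji'}$, in position $(i,j')$. Applying the Cauchy--Schwarz inequality entry by entry gives $|\mathcal K(F)|\le|K||F|$. Also $|A-A_0|^2=\rho^2b_1+\rho^4b_2+\rho^6b_3\le\rho^4S$. So
\[
2|\langle\xi,\Lambda\mathcal K(A-A_0)\rangle|\quad\le\quad2\rho^{-3}|K|\,\rho^2\sqrt S\quad\le\quad2\sqrt{2QS}\,.
\]

In $\mathcal K(I+A_0)$ only the terms with $j=i'$ survive. This matrix therefore lies in level $2$, and by (L3) each of its entries is a sum of at most two terms. Its norm is at most $1.1\sqrt2\,|K|$, and so
\[
2|\langle\xi,\Lambda\mathcal K(I+A_0)\rangle|\quad\le\quad3.2\,\rho^{-2}\sqrt{b_2}\,|K|\quad\le\quad3.2\sqrt{2QS}\,.
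\]

Finally, $\sum_eE_eZE_e$ has the entry $Z_{ji}$ at the edge $(i,j)$ and no other entries. It lies in level $1$, and by (L3) its norm is at most $|A_3|\le\rho^3$. Adding the three contributions,
\begin{equation}\label{eq:drift}
2\langle\xi,\beta\rangle\quad\ge\quad-5.2\sqrt{2QS}-2\rho^2\,.
\end{equation}

\medskip\noindent
\textbf{Step 4: Combining the estimates.}
We have $(\frac43+5.2)\sqrt{2QS}\le9.25\sqrt{QS}\le Q+22\,S$. Since $n\ge64$, we also have $\frac43(n-1)\ge84$. Thus \eqref{eq:total}, \eqref{eq:radial} and \eqref{eq:drift} yield
\begin{equation}\label{eq:E}
\mathcal E\quad\ge\quad\tfrac23\rho^{-2}D+S-2\rho^2\,.
\end{equation}

It remains to account for level $0$. The graph is connected, so $|A_0|^2\le C\big(D+(\tr A)^2\big)$. Since $\det(I+A)=1$, we have $|\tr A|\le C|A|^2\le C\rho^2$. Hence $b_0\le C\rho^{-2}D+C\rho^2$. Combining this with \eqref{eq:S} and \eqref{eq:E},
\[
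\mathcal E\quad\ge\quad c\,(b_0+b_1+b_2+b_3)-C\rho^2\quad=\quad c-C\rho^2\,.
\]
The lemma follows on taking $\rho_0$ small enough.
\end{proof}

\subsection{Uniform repulsion and its consequences}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Decrease $\rho_0$ so that $\{\rho\le\rho_0\}$ lies within the neighbourhood of the diagonal on which $Z$ is defined. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\rho_0/2]$ and to $0$ on $[\rho_0,\infty)$. Define $\Phi=\chi(\rho)/\rho$ on that neighbourhood, and $\Phi=0$ elsewhere on $M\times M$.

The function $\Phi$ is smooth off the diagonal. Near the diagonal, $|A|$ is comparable with the distance. So \eqref{eq:compare} gives
\begin{equation}\label{eq:Phi}
c\,\dist^{-1/3}-\,C\quad\le\quad\Phi\quad\le\quad C\dist^{-1}\,.
\end{equation}

Write $\Phi_t=\Phi(X_t,Y_t)$. By Lemmas \ref{lem:ito} and \ref{lem:key}, the drift of $\Phi_t$ is at most $-c\,\Phi_t$ while $\rho\le\rho_0/2$. Away from the diagonal both $\Phi_t$ and its drift are bounded, uniformly in $J$. So the drift is at most $-c\,\Phi_t+C$ everywhere off the diagonal.

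Let $\tau_r$ be the first time that $\Phi_t\ge r$. It\^o's formula gives
\[
\Expect{e^{c(t\wedge\tau_r)}\Phi_{t\wedge\tau_r}}\quad\le\quad\Phi(x,y)+\frac Cc\,e^{ct}\,.
\]
It follows that $\Prob{\tau_r\le t}\to0$ as $r\to\infty$, so the copies never meet. Fatou's lemma then gives
\[
\Expect{\Phi_t}\quad\le\quad e^{-ct}\Phi(x,y)+C/c\,.
\]
Together with \eqref{eq:Phi}, this proves \eqref{eq:main}.

Since $\dim M\ge2$, the function $\dist^{-1}$ is integrable with respect to $\pi\otimes\pi$. So every immersion coupling started from $\pi\otimes\pi$ satisfies
\[
\Prob{\dist(X_T,Y_T)<\eps}\quad\le\quad C\eps^{1/3}\qquad\text{for all }T\ge0\text{ and }\eps>0\,.
\]
Thus $p=0$, and Theorem \ref{thm:01}(ii) gives the assertions about the filtration.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:W}]
Suppose that $\varpi$ and $\kappa$ exist. Fix $x\ne y$ and a positive integer $T$. On each successive time interval of length $2^{-r}$, couple the two end-points optimally for $\varpi$, choosing the optimal coupling measurably in the starting pair. Fill in each path according to its conditional law given its own end-points. The resulting coupling satisfies
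\begin{equation}\label{eq:contract}
\Expect{\varpi(X_T,Y_T)}\quad\le\quad e^{-\kappa T}\varpi(x,y)\,.
\end{equation}
Each copy has the Markov property in the joint filtration at all multiples of $2^{-r}$.

The marginal laws do not depend on $r$, so the joint laws on path space are tight. Take a weak limit point as $r\to\infty$. The bound \eqref{eq:contract} passes to the limit because $\varpi$ is continuous. So does the Markov property at dyadic times, because $P_t$ is Feller. By continuity of paths it extends to all times, and the limit is an immersion coupling.

Choose $\eps>0$ such that \eqref{eq:main} gives $\Prob{\dist(X_T,Y_T)\ge\eps}\ge\frac12$ for all large $T$ and all immersion couplings from $(x,y)$. The metric $\varpi$ is bounded below by a positive constant on $\{\dist\ge\eps\}$. This contradicts \eqref{eq:contract} for large $T$.
\end{proof}

\begin{rem}
The obstruction belongs to continuous time. For each $h>0$, the transition density of \eqref{eq:example} on $M$ at time $h$ is bounded below. A coupling that may look ahead by $h$ can therefore succeed, with an exponential tail for the coupling time, however small $h$ may be.

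Nor can the obstruction be removed by writing the generator in a different way. Any stochastic flow with independent increments and this one-point motion has a two-point motion which is an immersion coupling. So no such flow synchronizes trajectories, whatever the number of driving noises.
\end{rem}

\section{Conclusion}

We have shown that uniformly ergodic hypoelliptic diffusions on compact manifolds fall into two classes. In the first, immersion couplings bring two copies as close as desired at a prescribed time, and the stationary filtration is Brownian. This class contains all distal systems, and so all left-invariant diffusions satisfying (A1)--(A3) on compact nilmanifolds. In the second, every immersion coupling keeps the copies apart, and the filtration cannot be immersed in any Brownian filtration. This class contains real-analytic reversible diffusions on homogeneous spaces. H\"ormander's condition and rapid mixing therefore do not suffice for immersion coupling, even in approximate form.

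Several questions remain. The example uses very many driving Brownian motions, and we have made no attempt to reduce their number. We do not know the least $k$ for which $p=0$ is possible, nor whether $k\le2$ always forces $p=1$. We also do not know whether $p=0$ can persist under all small smooth perturbations of the vector fields.

On the positive side, it is natural to ask whether distality can be replaced by the assumption that the stochastic flow has no positive Lyapunov exponent. The nested schedules of Section \ref{sec:deadline} may be extremely long, and sharp bounds on $T$ in terms of $\eps$ would be of interest already for nilmanifolds.

\begin{thebibliography}{99}

\bibitem{A} M.~Arnaudon, Appendice \`a l'expos\'e pr\'ec\'edent: la filtration naturelle du mouvement brownien index\'e par $\Reals$ dans une vari\'et\'e compacte, \emph{S\'eminaire de Probabilit\'es XXXIII}, Springer, 1999.

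\bibitem{AGH} L.~Auslander, L.~Green and F.~Hahn, \emph{Flows on Homogeneous Spaces}, Annals of Mathematics Studies 53, Princeton, 1963.

\bibitem{BGM} S.~Banerjee, M.~Gordina and P.~Mariano, Coupling in the Heisenberg group and its applications to gradient estimates, \emph{Ann. Probab.} 46 (2018).

\bibitem{BK16} S.~Banerjee and W.~S.~Kendall, Coupling the Kolmogorov diffusion: maximality and efficiency considerations, arXiv:1506.04804.

\bibitem{BK} S.~Banerjee and W.~S.~Kendall, Coupling polynomial Stratonovich integrals: the two-dimensional Brownian case, arXiv:1705.01600.

\bibitem{BS} P.~H.~Baxendale and D.~W.~Stroock, Large deviations and stochastic flows of diffeomorphisms, \emph{Probab. Theory Related Fields} 80 (1988).

\bibitem{BCK} G.~Ben Arous, M.~Cranston and W.~S.~Kendall, Coupling constructions for hypoelliptic diffusions: two examples, \emph{Proc. Sympos. Pure Math.} 57 (1995).

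\bibitem{Be} M.~B\'en\'efice, Couplings of Brownian motions on $SU(2)$ and $SL(2,\Reals)$, arXiv:2305.10017.

\bibitem{BJ} M.~Bonnefont and N.~Juillet, Couplings in $L^p$ distance of two Brownian motions and their L\'evy area, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020).

\bibitem{Bo} A.~Borel, Compact Clifford--Klein forms of symmetric spaces, \emph{Topology} 2 (1963).

\bibitem{BCS} N.~Bou-Rabee, S.~Cox and R.~Schieven, On couplings for kinetic Langevin diffusions, arXiv:2605.31088.

\bibitem{Cr} M.~Cranston, Gradient estimates on manifolds using coupling, \emph{J. Funct. Anal.} 99 (1991).

\bibitem{DFST} L.~Dubins, J.~Feldman, M.~Smorodinsky and B.~Tsirelson, Decreasing sequences of $\sigma$-fields and a measure change for Brownian motion, \emph{Ann. Probab.} 24 (1996).

\bibitem{E} M.~\'Emery, On certain almost Brownian filtrations, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005), 285--305.

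\bibitem{ES99} M.~\'Emery and W.~Schachermayer, A remark on Tsirelson's stochastic differential equation, \emph{S\'eminaire de Probabilit\'es XXXIII}, Springer, 1999.

\bibitem{ES01} M.~\'Emery and W.~Schachermayer, On Vershik's standardness criterion and Tsirelson's notion of cosiness, \emph{S\'eminaire de Probabilit\'es XXXV}, Springer, 2001.

\bibitem{F} H.~Furstenberg, The structure of distal flows, \emph{Amer. J. Math.} 85 (1963), 477--515.

\bibitem{HS} W.~Hebisch and A.~Sikora, A smooth subadditive homogeneous norm on a homogeneous group, \emph{Studia Math.} 96 (1990).

\bibitem{IW} N.~Ikeda and S.~Watanabe, \emph{Stochastic Differential Equations and Diffusion Processes}, North-Holland, 1981.

\bibitem{K86} W.~S.~Kendall, Nonnegative Ricci curvature and the Brownian coupling property, \emph{Stochastics} 19 (1986).

\bibitem{K07} W.~S.~Kendall, Coupling all the L\'evy stochastic areas of multidimensional Brownian motion, \emph{Ann. Probab.} 35 (2007), 935--953.

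\bibitem{K15} W.~S.~Kendall, Coupling, local times, immersions, arXiv:1212.1670.

\bibitem{KP} W.~S.~Kendall and C.~J.~Price, Coupling iterated Kolmogorov diffusions, \emph{Electron. J. Probab.} 9 (2004), 382--410.

\bibitem{LR} T.~Lindvall and L.~C.~G.~Rogers, Coupling of multidimensional diffusions by reflection, \emph{Ann. Probab.} 14 (1986).

\bibitem{R} D.~J.~Rudolph, Classifying the isometric extensions of a Bernoulli shift, \emph{J. Analyse Math.} 34 (1978).

\bibitem{T} B.~Tsirelson, Triple points: from non-Brownian filtrations to harmonic measures, \emph{Geom. Funct. Anal.} 7 (1997).

\bibitem{V} A.~M.~Vershik, The theory of decreasing sequences of measurable partitions, \emph{St. Petersburg Math. J.} 6 (1995).

\bibitem{Wa} J.~Warren, On the joining of sticky Brownian motion, \emph{S\'eminaire de Probabilit\'es XXXIII}, Springer, 1999.

\end{thebibliography}

\end{document}
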